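\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Zlb}{\overline{\Z}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rad}{\mathfrak{r}}
\newcommand{\rb}{\bar\rho}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ps}{\par\smallskip}
\newcommand{\pf}{{\it Proof: }}
\newcommand{\epf}{$\square$\par\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title[Growth of congruences in constant field extensions]{Growth of congruences between local systems in constant field extensions.}
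\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\it Abstract}: Let $X$ be a smooth curve over a finite field and $\rb$ a
semisimple mod $\ell$ representation of its geometric fundamental group, of any
rank and possibly reducible, where $\ell$ is odd and different from the
characteristic. We prove that a Frobenius-stable family of lifts of $\rb$ of
dimension $d>0$ contains, for every large $k$, at least $c\,\ell^{kd}$ local
systems whose field of moduli has degree exactly divisible by $\ell^k$. This is a
non-abelian form of the lower bound in Iwasawa's class number formula, and the
exponent is optimal in rank one. We deduce which degrees occur, up to a finite
set. In rank two, we decide when an Eisenstein series becomes congruent to cusp
forms in the constant $\Z_\ell$-extension, in terms of the zeros of an
$L$-function modulo $\ell$.

\medskip

\section*{Introduction}

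Let $X_0$ be a smooth geometrically connected curve over $\F_q$, $G$ its geometric
fundamental group and $\ell$ an odd prime not dividing $q$. Fix a semisimple
representation $\rb: G\rightarrow \GL_r(\overline{\F}_\ell)$ whose class is fixed
by Frobenius. The semisimple $\ell$-adic lifts of $\rb$ form a noetherian space
$\cS$ on which Frobenius acts. The periodic points are the {\it arithmetic}
lifts, and the {\it period} of such a lift is the degree over $\F_q$ of its field
of moduli. When $X_0$ is projective of genus $g$ and $\rb$ is the trivial
character, $\cS$ has dimension $2g$, and the number of points of period dividing
$n$ is the $\ell$-part of the class number of $X_0\otimes\F_{q^n}$. For $n$
sufficiently divisible it is a constant multiple of $|n|_\ell^{-2g}$. This is
Iwasawa's formula for constant field extensions. For $r>1$, the corresponding
problem is to count the automorphic forms over $\F_{q^n}(X_0)$ which lie in a given
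congruence class. \ps

We prove that if $Z\subset\cS$ is closed, irreducible of dimension $d>0$ and
stable under a power of Frobenius, then for {\it every} large $k$ at least
$$c\,\ell^{kd}$$
points of $Z$ have a period of $\ell$-adic valuation exactly $k$, even after a
proper closed subset has been removed from $Z$ (Theorem \ref{main}). It follows that
the set of periods is, up to a finite set, a finite union of progressions
$\{m\ell^k\}_{k\geq 0}$, which we identify. If $X_0$ is projective of genus
$g\geq 2$, one gets $c\,\ell^{k(r^2(2g-2)+2)}$ new cuspidal lifts at the $k$-th
step, whatever $\rb$ is. We do not prove an upper bound of the same order, so
only one half of a non-abelian Iwasawa formula is obtained here. \ps

Suppose further that $\rb=\chi_1\oplus\chi_2$ with $\chi_1\neq\chi_2$. We show that
cuspidal lifts appear in the constant $\Z_\ell$-extension itself if, and only if,
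two of the inverse roots of $L(\chi_1/\chi_2,T)$ modulo $\ell$ have ratio $q$, and
that they then appear in every high layer (Theorem \ref{eis}). For
$q\equiv 1 \bmod \ell$, this says that there are none exactly when all the zeros
are simple. \ps

Without a congruence condition, the irreducible local systems of given period on
a projective curve were counted by Drinfeld \cite{Dr1} in rank two and by Yu
\cite{Yu} in general. For absolutely irreducible $\rb$, the deformation ring is
smooth, and de Jong \cite{dJ} showed that his conjecture, since proved by Gaitsgory
\cite{Ga}, makes the fixed schemes of Frobenius finite and flat (see also
\cite{Dr2}). In that case B\"ockle and Khare \cite[Cor.~2.5]{BK} showed that the number
of lifts stabilizes in extensions of degree prime to $\ell$. Litt \cite{Li} proved
that arithmetic points are $\ell$-adically discrete. Esnault and Kerz \cite{EK}
conjectured that they are Zariski dense in each $Z$. They proved this for
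$Z=\cS$ with $\rb$ absolutely irreducible, and for tame $\rb$ of rank two on the
line minus three points. Theorem \ref{main} implies density for odd $\ell$, but density says
nothing about the number of points or about which periods occur, and these are our
concern. The model for our estimate is the work of Sen \cite{Se} and Lubin
\cite{Lu} on automorphisms of a disc of dimension one. \ps

When $\rb$ is reducible or $Z\neq\cS$, the formal scheme underlying $Z$ can be
singular. Its fixed schemes then have too many equations, and nothing obvious
prevents them from lying mostly in characteristic $\ell$. We first show, by a
weight argument in the Cayley--Hamilton algebra, that their generic fibres are
reduced, including at reducible points. We then replace the equations by $d$ of
them, at the cost of a Jacobian factor whose size does not depend on $k$. This
gives a zero estimate: a polynomial which vanishes at the new periodic points of
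the $k$-th step has degree at least a constant times $\ell^k$. For Theorem \ref{eis}
we also use Ribet's lemma \cite{Ri} and the adapted bases of Mazur and Wiles
\cite{MW}, in the form given by Bella\"iche and Chenevier \cite[\S 2]{BC}. \ps

\medskip

{\small {\sc Notation}}: $E\subset\Qlb$ is a finite extension of $\Q_\ell$, which
we enlarge when convenient, $\OO$ is its ring of integers, $\varpi$ a uniformizer
and $\F$ the residue field. A {\it point} of a complete noetherian local
$\OO$-algebra with finite residue field is an $\OO$-algebra homomorphism to
$\Qlb$. If $\psi$ is an automorphism of a ring, $I(\psi)$ is the ideal generated
by the elements $\psi(a)-a$. We write $\widehat{\Z}=\Z_\ell\times\Gamma$, so that
$\Gamma$ has order prime to $\ell$. All representations of profinite groups are
continuous.

\section{Reminders on pseudo-deformations}

We follow \cite{Ch} and \cite[\S\S 2--4]{EK}.

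\subsection{} Put $X=X_0\otimes\overline{\F}_q$, $X_n=X_0\otimes\F_{q^n}$ for
$n\geq 1$, and $G=\pi_1(X)$. Let $\rb:G\rightarrow\GL_r(\F)$ be semisimple and
isomorphic to its conjugate by Frobenius. The last condition always holds once
$q$ is replaced by a power. Let $R$ be the universal deformation ring over $\OO$
of the determinant law attached to $\rb$. It is a complete noetherian local ring,
topologically generated by the coefficients of the characteristic polynomials of
the elements of $G$, and its formation commutes with extensions of $\OO$. The ring
$R\otimes_{\OO}\Qlb$ is noetherian and Jacobson. Its maximal spectrum $\cS$ is the
set of classes of semisimple representations $G\rightarrow\GL_r(\Qlb)$ with
semisimplified reduction $\rb$. The irreducible ones form an open subset.

\subsection{}\label{action} Conjugation in $\pi_1(X_0)$ by a lift of Frobenius
induces an automorphism $\Phi$ of $R$, which does not depend on the lift. The rings
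$R/\m_R^j$ are finite, and the automorphisms which are trivial on $R/\m_R^2$ form a
pro-$\ell$ group. Hence $\Phi$ generates a continuous action of $\widehat{\Z}$, in
which $\Gamma$ acts through a finite quotient. The period of a periodic point of
$\cS$ is the product of the cardinalities of its orbits under $\Gamma$ and under
$\Z_\ell$.

\subsection{}\label{CH} Let $\EE$ be the universal Cayley--Hamilton quotient of
$R[[G]]$. The universal determinant factors through it, and we denote by
$T:\EE\rightarrow R$ its trace. By \cite[Prop.~3.6]{WE}, $\EE$ is a finite
$R$-module, and $G\rightarrow\EE^\times$ is continuous for the $\m_R$-adic topology. \ps

Let $\sigma\in\pi_1(X_n)$ lift the Frobenius of $\F_{q^n}$, so that
$\pi_1(X_n)=G\rtimes\sigma^{\widehat{\Z}}$. Conjugation by $\sigma$ induces a
$\Phi^n$-semilinear automorphism of the ring $\EE$. Set
$$R_n=R/I(\Phi^n),\qquad \EE_n=\EE\otimes_RR_n.$$
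Then $\sigma$ is an $R_n$-algebra automorphism of $\EE_n$, and $T\circ\sigma=T$ on
$\EE_n$. The group of $R_n$-linear automorphisms of $\EE_n$ is profinite. So if $G$
acts by left multiplication, $\EE_n$ becomes a continuous $R_n$-linear
representation of $\pi_1(X_n)$.

\subsection{} We shall use two deep facts about representations of $\pi_1(X_n)$. \ps

(F) Let $\F'$ be a finite field of characteristic $\ell$. In any representation
of $\pi_1(X_n)$ of finite dimension over $\F'((t))$, the image of $G$ is finite.
This is de Jong's conjecture \cite[Conj.~2.3]{dJ}, proved in \cite{Ga} for odd
$\ell$. It is our only reason for excluding $\ell=2$. \ps

(W) Fix $\iota:\Qlb\simeq\mathbb{C}$. Any lisse $\Qlb$-sheaf on $X_n$ has a finite
increasing filtration $(W_a)_{a\in\mathbb{R}}$ by lisse subsheaves, such that
$W_a/W_{<a}$ is pointwise $\iota$-pure of weight $a$ and is semisimple as a
representation of $G$. Indeed, irreducible lisse sheaves are $\iota$-pure by
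\cite[Thm.~VII.6]{La} and \cite[1.3.4]{De}, so \cite[Thm.~3.4.1]{De} applies.

\section{The fixed schemes of Frobenius}

\subsection{} For absolutely irreducible $\rb$, part (a) below is due to de Jong,
and at irreducible points part (b) is the rigidity lemma of \cite[\S 3.2]{Li}.
Working in $\EE_n$ lets us treat all points at once.

\begin{prop}\label{fixed} Let $n\geq 1$. \ps
(a) $R_n$ is a finite $\OO$-module. \ps
(b) $R_n[1/\ell]$ is reduced.
\end{prop}

\pf Suppose that $R_n/\varpi$ has positive dimension. By normalizing a quotient
domain of dimension one, we get a local homomorphism $R_n\rightarrow\F'[[t]]$ with
infinite image. By (F), the image of $G$ in the algebra
$\EE_n\otimes_{R_n}\F'((t))$ is finite. Over an algebraic closure of $\F'((t))$, the
determinant of this algebra comes from a representation \cite[Thm.~2.12]{Ch}. So the
roots of the characteristic polynomial of any element of $G$ are roots of unity,
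and its coefficients lie in $\F'$. These coefficients generate $R_n$
topologically, so the image of $R_n$ is finite. This contradiction proves (a). \ps

For (b) we may replace $n$ by a multiple, since a quotient of a finite product of
fields is reduced. So assume that $X_n$ has a rational point, and take for
$\sigma$ a Frobenius element at this point. Put $B=R_n\otimes_{\OO}\Qlb$, and let
$V$ be the $\Qlb$-span of $G$ in $\EE_n\otimes_{\OO}\Qlb$. It is a $\Qlb$-algebra of
finite dimension and, by \S\ref{CH}, a lisse sheaf on $X_n$. Let $\rad$ be its
radical, which is stable under $\sigma$. \ps

The steps $W_a$ of the filtration (W) are left ideals of $V$, and the graded
pieces are semisimple $V$-modules. Hence $\rad W_a\subset W_{<a}$. The unit of $V$
is fixed by $\sigma$, so it lies in $W_0$, and therefore $\rad\subset W_{<0}$. It follows that
$\sigma-1$ is bijective on $\rad$. As $T\circ\sigma=T$, we get $T(\rad)=0$. \ps

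The central function $T:V\rightarrow B$ thus factors through the product of matrix
algebras $V/\rad$. It has the form $\sum_i b_i\tr_i$, where $\tr_i$ is the trace of
the $i$-th factor and $b_i=T(e_i)$ for an idempotent $e_i$ of $V$. The
pseudo-character identity of dimension $r$, applied to $(e_i,\dots,e_i)$, reads
$$b_i(b_i-1)\cdots(b_i-r)=0.$$
So the $b_i$ generate a reduced subalgebra of $B$. It contains $T(G)$, which
generates $B$ by (a) and Newton's formulas. \epf

\section{Periodic points of an automorphism of a local ring}

This section is pure commutative algebra.

\subsection{}\label{setting} Let $(C,\m)$ be a complete noetherian local
$\OO$-algebra with residue field $\F$, and $\varphi$ an $\OO$-automorphism of $C$
which is trivial on $C/\m^2$. For $k\geq 0$ put
$$\Delta_k=\varphi^{\ell^k}-1,\qquad J_k=I(\varphi^{\ell^k}).$$

\begin{lemma}\label{contr} (a) We have $J_k\subset(\ell)+\m^{\ell^k}$ and
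$J_{k+1}\subset((\ell)+\m^{\ell^k})J_k$. \ps
(b) If $k\geq 1$, then $\ell J_k\subset J_{k+1}+((\ell^2)+\m^{\ell^{k-1}})J_k$.
\end{lemma}

\pf Expanding $\Delta_k(x_0\cdots x_t)$ as a telescoping sum gives
\begin{equation}\label{tele}
\Delta_k(\m^{t+1})\subset\m^tJ_k.
\end{equation}
Since $J_0\subset\m^2$, it follows that $\Delta_0^j(C)\subset\m^{j+1}$ for
$j\geq 1$. Now $\Delta_k=\sum_{j=1}^{\ell^k}\binom{\ell^k}{j}\Delta_0^j$, and the
$j$-th coefficient has $\ell$-adic valuation $k-v_\ell(j)$. Hence $\Delta_k(C)$ lies
in $(\ell)+\m^{\ell^k+1}$, and also in $(\ell^2)+\m^{\ell^{k-1}+1}$ if $k\geq 1$. By
(\ref{tele}), $\Delta_k^2(C)$ lies in $((\ell)+\m^{\ell^k})J_k$, and in
$((\ell^2)+\m^{\ell^{k-1}})J_k$ if $k\geq 1$. Both assertions now follow from
$$\Delta_{k+1}=(1+\Delta_k)^\ell-1\in\ell\Delta_k+\Delta_k^2\,\Z[\Delta_k].$$
\epf

\subsection{} For the rest of this section, we assume that $C$ is a domain of
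dimension $d+1\geq 2$, flat over $\OO$, and that $C/\varpi$ is reduced. We fix a
nonzero $f\in C$, and we assume for all $k\geq 0$: \ps

(H1) $C/(\varpi,J_k)$ has finite length; \ps

(H2) for each maximal ideal $x$ of $C[1/\ell]$ containing $J_k$, the ideal
$J_kC_x$ either contains $f$ or is the maximal ideal of $C_x$. \ps

Let $\Sigma_k$ be the set of points of $C$ which have period exactly $\ell^{k+1}$
under $\varphi$ and at which $f$ does not vanish. It is finite by (H1), and stable
under $\mathrm{Gal}(\Qlb/E)$.

\begin{prop}\label{count} There is $c>0$ such that $|\Sigma_k|\geq c\,\ell^{kd}$
for all large $k$.
\end{prop}

Dividing $f$ by a power of $\varpi$, we may assume that $f\notin\varpi C$. As
$C/\varpi$ is reduced, there is a minimal prime $\p$ of $\varpi C$ with
$f\notin\p$, and $\p C_\p=\varpi C_\p$. The domain $C/\p$ has dimension $d$. Let
$\kappa$ be its field of fractions. Since $C/\p$ is finite over a power series ring
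in $d$ variables over $\F$, we have $[\kappa:\kappa^\ell]=\ell^d$. So
$\Omega_{\kappa/\F}$ has dimension $d$.

\begin{lemma}\label{coord} There are $y_1,\dots,y_d\in\m$ such that: \ps
(a) $\varpi,y_1,\dots,y_d$ is a system of parameters of $C$, \ps
(b) $dy_1,\dots,dy_d$ is a basis of $\Omega_{\kappa/\F}$, \ps
(c) for every $k$, $\varpi,\Delta_ky_1,\dots,\Delta_ky_d$ is a system of parameters
of $C$.
\end{lemma}

\pf Suppose that $y_1,\dots,y_{i-1}$ have been chosen, with $i\leq d$. It suffices to
choose $y_i$ outside the following subgroups of the compact additive group $\m$: \ps

-- the minimal primes of $(\varpi,y_1,\dots,y_{i-1})$; \ps

-- the group of $y$ such that $dy$ lies in the span of $dy_1,\dots,dy_{i-1}$; \ps

-- for each $k$ and each minimal prime $\q$ of
$(\varpi,\Delta_ky_1,\dots,\Delta_ky_{i-1})$, the group of $y$ such that
$\Delta_ky\in\q$. \ps

There are countably many of them, and they are closed. For the second, this is because it is
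the preimage of a submodule of the finite $(C/\p)^\ell$-module $C/\p$. By Baire's
theorem, we need only check that none of them contains a power $\m^s$. \ps

The primes above have height at most $d$, so they differ from $\m$. This settles the
first type. If the second group contained $\m^s$, then for $t\in\m\setminus\p$ it
would contain $t^{\ell s}C$, and $dy_1,\dots,dy_{i-1}$ would span
$\Omega_{\kappa/\F}$. If a group of the third type contained $\m^s$, choose
$t\in\m^s\setminus\q$. The formula
$$\Delta_k(at)=\Delta_k(a)\,t+\varphi^{\ell^k}(a)\,\Delta_k(t)$$
would give $\Delta_k(a)\in\q$ for all $a\in C$. Then $(\varpi,J_k)\subset\q$,
contrary to (H1). \epf

We fix such elements and put $K_k=(\Delta_ky_1,\dots,\Delta_ky_d)\subset J_k$.

\begin{lemma}\label{jac} There are $\delta\in C\setminus\p$ and, for each $k$, an
element $\delta_k\equiv\delta \bmod J_k$ such that $\delta_kJ_k\subset K_k$.
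\end{lemma}

\pf Write $C=\OO[[Z_1,\dots,Z_u]]/I$, where $Z_j$ maps to $z_j\in\m$ and $z_j=y_j$
for $j\leq d$. Since $\p C_\p=\varpi C_\p$, the space $\Omega_{\kappa/\F}$ is the
quotient of $\bigoplus_j\kappa\,dZ_j$ by the differentials of the elements of $I$.
By Lemma \ref{coord} (b), there are $P_{d+1},\dots,P_u\in I$ such that
$$\delta=\det\Big(\frac{\partial P_i}{\partial Z_j}(z)\Big)_{d<i,j\leq u}\notin\p.$$
Write $P_i(Z')-P_i(Z)=\sum_jP_{ij}(Z,Z')(Z'_j-Z_j)$, with
$P_{ij}(Z,Z)=\partial P_i/\partial Z_j$. Evaluating at $z$ and
$z'=\varphi^{\ell^k}(z)$, we get
$$\sum_{j>d}P_{ij}(z,z')\,\Delta_kz_j\in K_k.$$
Put $\delta_k=\det(P_{ij}(z,z'))_{d<i,j\leq u}$. Then $\delta_k\equiv\delta\bmod J_k$,
and Cramer's rule gives $\delta_k\Delta_kz_j\in K_k$ for all $j$. The elements
$\Delta_kz_j$ generate $J_k$. \epf

The next lemma is a special case of the Ratliff--Rees theorem on colon ideals of
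parameters (see \cite[\S 5.4]{HS}). We give a direct argument.

\begin{lemma}\label{integral} Let $h\in C\cap K_k[1/\ell]$. Then $h$ satisfies an
equation $h^e+c_1h^{e-1}+\dots+c_e=0$ with $c_i\in K_k^i$.
\end{lemma}

\pf By Lemma \ref{coord} (c), the map $B=\OO[[T_1,\dots,T_d]]\rightarrow C$ sending
$T_i$ to $\Delta_ky_i$ is finite. It is injective because both rings have dimension
$d+1$. As $B$ is normal, the minimal polynomial of $h$ over its fraction field has
coefficients $c_i\in B$. Let $w$ be the $(T_1,\dots,T_d)$-adic valuation of $B$,
extended to an algebraic closure of the fraction field. We have $w(\ell)=0$, and
$w\geq 0$ on elements integral over $B$. Write $\ell^sh=\sum_i a_iT_i$ with $a_i\in C$.
This relation shows that $w\geq 1$ on every conjugate of $h$. Hence $w(c_i)\geq i$,
that is, $c_i\in(T_1,\dots,T_d)^i$. \epf

\subsection{} We can now prove Proposition \ref{count}. The ring $C/\p$ is finite
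over its subring $\F[[y_1,\dots,y_d]]$. Extend the order valuation of this power
series ring to a valuation $\nu$ of $\kappa$, and regard $\nu$ as a function on $C$,
with value $\infty$ on $\p$. For an ideal $J$ of $C$, let $\nu(J)$ be the minimum of
$\nu$ on $J$. Put $\mu=\nu(\m)$, which is positive by Lemma \ref{coord} (a). The numbers
$\nu(\delta)$ and $\nu(f)$ are finite, and so is $\nu(J_k)$ by (H1). Lemma
\ref{contr} (a) gives
\begin{equation}\label{gain}
\nu(J_k)\geq\mu\ell^k,\qquad \nu(J_{k+1})\geq\nu(J_k)+\mu\ell^k.
\end{equation}
In particular $\nu(\delta_{k+1})=\nu(\delta)$ if $k$ is large, which we assume. \ps

Let $P\in E[Y_1,\dots,Y_d]$ be a nonzero polynomial such that $P(y)$ vanishes on
$\Sigma_k$. We claim that
\begin{equation}\label{zero}
\deg P\geq\mu\ell^k-\nu(\delta f).
\end{equation}
Scale $P$ so that its coefficients lie in $\OO$ and are not all divisible by
$\varpi$. Then $\nu(P(y))\leq\deg P$. Choose $b\in J_k$ with $\nu(b)=\nu(J_k)$, and put
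$$h=f\,b\,P(y).$$
At a point fixed by $\varphi^{\ell^{k+1}}$, one of the three factors vanishes: either $f$
does, or the point is fixed by $\varphi^{\ell^k}$ and $b$ does, or the point lies in
$\Sigma_k$. By (H2), $h$ therefore belongs to $J_{k+1}C_x$ for every maximal ideal $x$
of $C[1/\ell]$. So $h\in J_{k+1}[1/\ell]$, and $\delta_{k+1}h\in K_{k+1}[1/\ell]$ by
Lemma \ref{jac}. Lemma \ref{integral} now gives
$$\nu(\delta f)+\nu(J_k)+\nu(P(y))=\nu(\delta_{k+1}h)\geq\nu(K_{k+1})\geq\nu(J_{k+1}).$$
Together with (\ref{gain}), this proves (\ref{zero}). \ps

Let $D$ be the largest integer less than $\mu\ell^k-\nu(\delta f)$. It is positive for
large $k$. If $|\Sigma_k|<\binom{D+d}{d}$, some nonzero polynomial in $y$ of degree at
most $D$ vanishes on $\Sigma_k$. By Galois descent we may take its coefficients in
$E$, and this contradicts (\ref{zero}). Hence $|\Sigma_k|\geq\binom{D+d}{d}$. \epf

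\section{Growth of the number of arithmetic lifts}

\subsection{} We return to the space $\cS$.

\begin{thm}\label{main} Let $Z\subset\cS$ be an irreducible closed subset of
dimension $d\geq 1$, stable under a power of $\Phi$, and let $W\subsetneq Z$ be closed.
There is $c>0$ such that, for all large $k$, the set $Z\setminus W$ contains at least
$c\,\ell^{kd}$ periodic points whose period has $\ell$-adic valuation exactly $k$.
\end{thm}

\pf Enlarge $E$ so that the ideal of $Z$ is defined over $E$. Then $Z$ is the set of
points of an $\OO$-flat quotient $A$ of $R$, of dimension $d+1$, such that
$A\otimes_{\OO}\Qlb$ is a domain. These properties persist when $E$ is enlarged. The
normalization $C$ of $A$ is a complete local domain, finite over $A$. Its residue field
is $\F$, since otherwise Hensel's lemma would embed a nontrivial extension of $E$ in its
fraction field. \ps

We first arrange that $C/\varpi$ is reduced. We use Epp's theorem \cite{Ep}: if
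$\OO\rightarrow V$ is an extension of discrete valuation rings, and if the largest
perfect subfield of the residue field of $V$ is algebraic over $\F$, then there is a
finite extension $\OO'$ of $\OO$ such that the normalization of $V\otimes_{\OO}\OO'$ has
ramification index one over $\OO'$ at all its maximal ideals. This property is
preserved by further extensions of $\OO'$, because the residue field of $\OO'$ is perfect. Take
$V=C_\p$, where $\p$ is one of the finitely many height one primes containing $\varpi$.
The hypothesis holds: a nonzero element of the fraction field of $C/\p$ which is an
$\ell^j$-th power for all $j$ is a unit of the normalization of $C/\p$, and then a root of
unity. So after enlarging $E$, we may assume that $\varpi$ is a uniformizer of each
$C_\p$. As $C$ is normal, $C/\varpi$ has no embedded prime, and it is reduced. \ps

Choose $n_0\geq 1$ such that $\varphi=\Phi^{n_0}$ acts on $A$, hence on $C$, and is
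trivial on $C/\m^2$. Choose a nonzero $f\in A$ which vanishes on $W$ and satisfies
$fC\subset A$. Let $J_k\subset C$ be as in \S\ref{setting}, and let $I_k\subset A$ be the
image of $I(\Phi^{n_0\ell^k})$. We have $I_k\subset J_k$, so (H1) follows from
Proposition \ref{fixed} (a). \ps

Let $x$ be a maximal ideal of $C[1/\ell]$ containing $J_k$, and let $x_0$ be the maximal
ideal of $A[1/\ell]$ below it. By Proposition \ref{fixed}, $(A/I_k)[1/\ell]$ is a product
of fields, so $I_k$ generates the maximal ideal of $A_{x_0}$. If $f\in x_0$, then
$f\in J_kC_x$. If not, then $C_x=A_{x_0}$ and $J_kC_x$ is maximal. This is (H2). \ps

Proposition \ref{count} therefore applies. Since $A[1/f]=C[1/f]$, the set $\Sigma_k$
injects into $Z\setminus W$, and this injection preserves periods under $\varphi$. A point
of period $\ell^{k+1}$ under $\varphi$ has, under $\Phi$, a period of $\ell$-adic
valuation $k+1+v_\ell(n_0)$. Shifting $k$ gives the theorem. \epf

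\subsection{} Let $U\subset\cS$ be a $\Phi$-stable open subset, for instance $\cS$ or the
irreducible locus. For $m$ prime to $\ell$, let $U_m$ be the set of points of $U$ whose
$\Gamma$-orbit has $m$ elements. By \S\ref{action}, $U_m$ is locally closed and
$\Phi$-stable, and it is empty for all but finitely many $m$. Put $d_m=\dim U_m$.

\begin{cor}\label{periods} If $d_m\geq 1$, there is $c>0$ such that $U$ has at least
$c\,\ell^{kd_m}$ points of period exactly $m\ell^k$ for all large $k$. Up to a finite
set, the set of periods of points of $U$ is
$$\{m\ell^k\ :\ k\geq 0,\ d_m\geq 1\}.$$
\end{cor}

\pf The periodic points of $U_m$ are the points of $U$ whose period has the form
$m\ell^k$. If $d_m\geq 1$, apply Theorem \ref{main} to the closure $Z$ of a component of
$U_m$ of dimension $d_m$, with $W=Z\setminus U_m$. Otherwise $U_m$ is finite. \epf

The points just constructed have very ramified coefficient fields. The following bound is
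of a standard type in $\ell$-adic dynamics (compare \cite{Fa} and \cite[\S 4]{Li}).

\begin{prop}\label{ram} There is $c'>0$ with the following property. If a periodic point
of $\cS$ has period divisible by $\ell^k$ and is defined over a finite extension $L$ of
$E$, then the ramification index $e$ of $L/\Q_\ell$ is at least $c'\ell^k$.
\end{prop}

\pf Apply \S\ref{setting} to $C=R$ and to a suitable power $\varphi$ of $\Phi$. Let $x$ be
a point of period $\ell^{j+1}$ under $\varphi$, with $j\geq 1$. Then $x(J_{j+1})=0$ and
$x(J_j)\neq 0$. Taking valuations in Lemma \ref{contr} (b), we get
$1\geq\min(2,\ell^{j-1}/e)$. Hence $e\geq\ell^{j-1}$. \epf

\subsection{} From now on, $X_0$ is projective of genus $g\geq 2$. The cohomology of $G$ is
then that of $X$, and it satisfies Poincar\'e duality. We recall a well-known consequence.

\begin{lemma}\label{smooth} Let $\rho$ be a representation of $G$ of rank $r$ over $\F$
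(resp.\ over $E$) whose endomorphisms are scalar. Its deformation ring is a power series
ring over $\OO$ (resp.\ over $E$) in $r^2(2g-2)+2$ variables.
\end{lemma}

\pf The trace map from $H^2(G,\ad\,\rho)$ to the $H^2$ of the trivial module is dual to the
inclusion of the scalars in $H^0(G,\ad\,\rho)$, so it is an isomorphism. It sends the
obstruction to lifting a deformation of $\rho$ to the obstruction to lifting its
determinant. The latter vanishes, because the maximal abelian pro-$\ell$ quotient of $G$ is
a free $\Z_\ell$-module. The number of variables is given by the Euler characteristic. \epf

\begin{cor}\label{proj} Put $d=r^2(2g-2)+2$. For any $\rb$ there is $c>0$ such that, for
all large $k$, at least $c\,\ell^{kd}$ irreducible arithmetic lifts of $\rb$ have a period of
$\ell$-adic valuation exactly $k$.
\end{cor}

\pf We first find one irreducible point of $\cS$. Let $\Pi$ be the fundamental group of a
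closed surface of genus $g$. A lift of $X$ to characteristic zero gives a surjection
$\widehat{\Pi}\rightarrow G$. Let $\mathcal{V}$ be the set of homomorphisms
$\Pi\rightarrow\GL_r(\Zlb)$ which reduce to $\rb$. It is open for the $\ell$-adic topology in
the variety $\Hom(\Pi,\GL_r(\Qlb))$. It is not empty, since the absolutely irreducible
summands of $\rb$ lift by Lemma \ref{smooth}. This variety is irreducible \cite{RBC}, so
$\mathcal{V}$ is Zariski dense and contains an irreducible representation $\rho$. \ps

Let $H$ be the kernel of $\rb$ in $G$, and $H'$ its preimage in $\widehat{\Pi}$. By
Grothendieck's specialization theorem \cite[X.3.9]{SGA}, applied to the cover defined by $H$,
the groups $H'$ and $H$ have the same maximal pro-$\ell$ quotient. As $\rho(H')$ is pro-$\ell$,
$\rho$ factors through $G$. \ps

Enlarge $E$ so that $\rho$ is defined over it. The completed local ring of $R[1/\ell]$ at an
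absolutely irreducible point is the deformation ring of that point \cite[\S 4]{Ch}. By Lemma
\ref{smooth}, $\rho$ lies on a component $Z$ of $\cS$ of dimension $d$. Apply Theorem
\ref{main}, taking for $W$ the reducible locus of $Z$. \epf

{\bf Remarks:} \ps

\noindent i) An irreducible lift of period $n$ extends to a representation of $\pi_1(X_n)$
with determinant of finite order. By \cite{La}, it then corresponds to an everywhere
unramified cuspidal representation of $\GL_r$ over $\F_{q^n}(X_0)$. So Corollary \ref{proj}
counts cusp forms in a congruence class which do not come from a smaller constant field. By
Proposition \ref{ram} and Chebotarev's theorem, the Hecke field of each of them has a place
above $\ell$ with ramification index at least a constant times $\ell^k$. \ps

\noindent ii) For $r=1$ the fixed points of $\Phi^n$ are at most as numerous as the $\ell$-part
of $|\mathrm{Pic}^0(X_n)|$, which is $O(|n|_\ell^{-2g})$. The exponent in Theorem \ref{main} thus
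cannot be raised in general. We do not know whether the count of Corollary \ref{proj} is
$O(\ell^{kd})$ for $r\geq 2$. An upper bound seems to require a quantitative form of (F).

\section{Eisenstein congruences and zeros of $L$-functions}

\subsection{} Let $\chi_1,\chi_2:\pi_1(X_0)\rightarrow\F^\times$ be characters with distinct
restrictions to $G$. Take $\rb=\chi_1\oplus\chi_2$ and put $\chi=\chi_1/\chi_2$. We assume that
$\F$ contains the eigenvalues $\alpha_1,\dots,\alpha_{2g-2}$ of the geometric Frobenius on
$H^1(G,\chi)$, so that
$$L(\chi,T)=\prod_{i=1}^{2g-2}(1-\alpha_iT)\in\F[T].$$
Let $n(\alpha)$ be the number of indices $i$ with $\alpha_i=\alpha$, and let $\lambda$ be the
multiplicity of the eigenvalue $1$ on $H^1(G,\F)$. Put $\varepsilon=1$ if $q\equiv 1\bmod\ell$,
and $\varepsilon=0$ otherwise.

\begin{thm}\label{eis} The following conditions are equivalent: \ps

i) some irreducible lift of $\rb$ has period a power of $\ell$, \ps

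ii) for all large $k$, some irreducible lift of $\rb$ has period exactly $\ell^k$, \ps

iii) there are indices $i\neq j$ with $\alpha_j=q\alpha_i$. \ps

\noindent For such a pair of indices, there is $c>0$ such that the number of lifts in ii) is at
least $c\,\ell^{kd}$ for all large $k$, where
$$d=2\lambda+n(\alpha_i)+n(\alpha_j)-1-\varepsilon\geq 1.$$
\end{thm}

We begin with some preliminaries. Twisting $\chi_1$ by a character of $\widehat{\Z}$ does not
change $\cS$, and it multiplies all the $\alpha_i$ by one constant. On a finite-dimensional
representation of $\widehat{\Z}$ over $\F$, the space of $\Gamma$-invariants is the generalized
eigenspace of Frobenius for the eigenvalue $1$, and taking $\Gamma$-invariants is exact. By
Poincar\'e duality,
\begin{equation}\label{dims}
\begin{gathered}
\dim H^1(G,\chi)^\Gamma=n(1),\qquad \dim H^1(G,\chi^{-1})^\Gamma=n(q),\\
\dim H^2(G,\F)^\Gamma=\varepsilon.
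\end{gathered}
\end{equation}
If $\varepsilon=1$, the cup product is a perfect pairing between the first two spaces. If
$\varepsilon=0$, it is zero on them. Hence iii) holds if, and only if, after some twist of
$\chi_1$: \ps

$(*)$ there are nonzero $\beta\in H^1(G,\chi)^\Gamma$ and $\gamma\in H^1(G,\chi^{-1})^\Gamma$
with $\beta\cup\gamma=0$. \ps

Fix $s\in G$ with $\chi_1(s)\neq\chi_2(s)$. As in \cite[\S 2]{BC}, we write lifts
$\rho=(\rho_{ab})$ in a basis in which $\rho(s)$ is diagonal, with entries $s_1,s_2$ lifting
$\chi_1(s),\chi_2(s)$. We then have
\begin{equation}\label{adapted}
\begin{gathered}
\rho_{11}(h)=\frac{\tr\,\rho(sh)-s_2\,\tr\,\rho(h)}{s_1-s_2},\\
\rho_{12}(h)\rho_{21}(h')=\rho_{11}(hh')-\rho_{11}(h)\rho_{11}(h').
\end{gathered}
\end{equation}

\subsection{} Clearly ii) implies i). Let us show that i) implies iii). Let $\rho$ be an
irreducible lift of period $n$, a power of $\ell$. It extends to a representation of
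$\pi_1(X_n)$, which we may assume to be defined over $\OO$. As $\chi_1$ and $\chi_2$ are distinct
on $G$ and fixed by Frobenius, the semisimplified reduction of this extension is a sum of two
characters which agree with $\chi_1$ and $\chi_2$ on $G$. Every element of $\F^\times$ is an $n$-th
power. So after twisting $\chi_1$ and $\chi_2$, we may assume that they are these two characters. \ps

Since $\rho$ is irreducible, we can scale the adapted basis so that the values of $\rho_{12}$
generate $\OO$ and those of $\rho_{21}$ generate $\varpi^t\OO$, with $1\leq t<\infty$. Modulo
$\varpi$, the functions $\rho_{12}/\chi_2$ and $\varpi^{-t}\rho_{21}/\chi_1$ are nonzero cocycles
on $\pi_1(X_n)$, with values in $\chi$ and $\chi^{-1}$. They vanish at $s$, so they are not
coboundaries. Their classes stay nonzero on $G$, because $H^0(G,\chi^{\pm1})=0$. We obtain nonzero
$\Gamma$-invariant classes $\beta$ and $\gamma$. \ps

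By (\ref{adapted}), $\rho_{11}$ is a character modulo $\varpi^t$. Its restriction to $G$ lifts to a
character $\eta:G\rightarrow\OO^\times$, as in the proof of Lemma \ref{smooth}. Write
$\rho_{11}=\eta\,(1+\varpi^t\xi)$ on $G$. Then (\ref{adapted}) gives
$$\xi(hh')-\xi(h)-\xi(h')\equiv\frac{\rho_{12}(h)\,\varpi^{-t}\rho_{21}(h')}{\chi_1(hh')}
\pmod\varpi.$$
The right-hand side represents $\beta\cup\gamma$, so $(*)$ holds.

\subsection{} Assume finally iii), and twist $\chi_1$ so that $\alpha_i=1$. Choose $\beta$ and
$\gamma$ as in $(*)$. Let $G'$ be the preimage of $\Gamma$ in $\pi_1(X_0)$. We have
$H^1(G',\chi)=H^1(G,\chi)^\Gamma$, so $\beta$ defines a representation $\rho_\beta$ of $G'$, an
extension of $\chi_2$ by $\chi_1$ which does not split on $G$. By Lemma \ref{smooth}, the
deformation ring $R_\beta$ of $\rho_\beta|_G$ is a power series ring over $\OO$. \ps

The group $\Gamma$ acts on $R_\beta$ through a finite quotient of order prime to $\ell$, and the
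natural map $R\rightarrow R_\beta$ is equivariant. Such an action is linear in suitable
coordinates. The largest quotient $R'$ of $R_\beta$ on which $\Gamma$ acts trivially is therefore a
power series ring over $\OO$, with tangent space $H^1(G,\ad\,\rho_\beta)^\Gamma$. The graded pieces of
$\ad\,\rho_\beta$ are $\chi$, $\F^2$ and $\chi^{-1}$. Using (\ref{dims}) and the additivity of Euler
characteristics, we find
$$1-\dim H^1(G,\ad\,\rho_\beta)^\Gamma+\varepsilon=2(1-\lambda+\varepsilon)-n(1)-n(q).$$
So $R'$ has exactly $d$ variables. \ps

Let $\mathfrak{b}\subset\ad\,\rho_\beta$ be the submodule of upper triangular matrices. Since
$H^2(G,\chi)=0$, the group $H^2(G,\mathfrak{b})$ injects into $H^2(G,\F)^2$. The connecting map
sends $\gamma\in H^1(G,\ad\,\rho_\beta/\mathfrak{b})$ to an element whose two components there are
$\pm\beta\cup\gamma=0$. Hence $\gamma$ lifts to $H^1(G,\ad\,\rho_\beta)^\Gamma$. \ps

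Write the universal deformation $\rho$ over $R'$ in an adapted basis, scaled so that
$\rho_{12}(h_0)=1$ for some $h_0\in G$. This is possible because $\beta\neq 0$. The tangent vector
lifting $\gamma$ shows that $\rho_{21}(h_1)\neq 0$ for some $h_1\in G$. Choose a maximal ideal $x$ of
$R'[1/\ell]$ which does not contain $\rho_{21}(h_1)$. The representation at $x$ is absolutely
irreducible. By (\ref{adapted}), its trace determines $\rho_{11}$ and $\rho_{22}$, then $\rho_{21}$
(take $h=h_0$), then $\rho_{12}$ (take $h'=h_1$). So the fibre of
$\mathrm{Spec}\,R'[1/\ell]\rightarrow\mathrm{Spec}\,R[1/\ell]$ through $x$ has finitely many closed
points. As $R'[1/\ell]$ is Jacobson, this fibre has dimension zero. \ps

Let $A$ be the image of $R$ in $R'$, and $x_0$ the maximal ideal of $A[1/\ell]$ below $x$. The
dimension inequality for local homomorphisms gives $\dim A_{x_0}\geq\dim R'_x=d$. Moreover $\Gamma$
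acts trivially on $A$. If $U$ is the irreducible locus, we thus have $d_1\geq d$ in the notation of
Corollary \ref{periods}. That corollary gives ii), together with the stated bound. \epf

Theorem \ref{eis} can be applied to each $X_m$ with $m$ prime to $\ell$. It shows that
$\chi_1\oplus\chi_2$ has cuspidal lifts in the constant $\Z_\ell$-extension of $\F_{q^m}(X_0)$ exactly
when one of the ratios $q\alpha_i/\alpha_j$, with $i\neq j$, is an $m$-th root of unity.

\end{document}
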